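\documentclass[11pt,a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{fullpage,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\one}{\ensuremath{(\mathrm{i})}}
\newcommand{\two}{\ensuremath{(\mathrm{ii})}}
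\newcommand{\three}{\ensuremath{(\mathrm{iii})}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\modA}{\operatorname{mod}(A)}

\begin{document}

\title{A Special McKay correspondence in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every finite abelian subgroup $G\subset\GL(3)$, the quotient $\Aff^3/G$ has a projective resolution that is a fine moduli space of quiver representations whose tautological bundle is tilting. The same holds for every toric threefold singularity, and more generally for every rational threefold singularity with a good action of a two-dimensional torus. No Gorenstein hypothesis is needed. The main tool extends Van den Bergh's construction of tilting bundles from a single morphism with one-dimensional fibres to a tower of such morphisms.
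\end{abstract}

\maketitle

\section{Introduction}

Let $G\subset \GL(2,\kk)$ be a finite abelian group and let $X$ be the minimal resolution of $\Aff^2_\kk/G$. Craw~\cite{Craw} and Wemyss~\cite{Wemyss} realised $X$ as a fine moduli space of representations of a quiver with relations, in such a way that the tautological bundle is tilting. This form of the \emph{Special McKay correspondence} describes both $X$ and its derived category by means of one algebra, whether or not $G$ lies in $\SL(2,\kk)$. Behind it stands the theorem of Van den Bergh~\cite{VDB} that a resolution of a rational singularity has a tilting bundle if its fibres have dimension at most one. Karmazyn~\cite{Karmazyn} extended the moduli description to that generality.

The resolutions of a threefold singularity usually have surfaces among their fibres, and the known general results require the singularity to be Gorenstein. Bridgeland--King--Reid~\cite{BKR} treat finite subgroups of $\SL(3,\kk)$, and Ishii--Ueda~\cite{IshiiUeda} treat Gorenstein toric threefolds. For other subgroups of $\GL(3,\kk)$, the representations of $G$ no longer supply the right bundles. Kawamata~\cite{Kawamata} shows that the derived category of a certain partial resolution is a semiorthogonal component of the $G$-equivariant derived category; see also Krug--Ploog--Sosna~\cite{KPS} for scalar actions. In the other direction, the economic resolution of a terminal quotient singularity of index $r$ has a moduli description with $r$ tautological bundles~\cite{Jung,Kedzierski}, but its Grothendieck group has rank $2r-1$. Toda--Uehara~\cite{TodaUehara} do allow two-dimensional fibres, provided that there is a globally generated ample line bundle $L$ with $H^2(L^{-1})=0$, which is a strong restriction on the exceptional surfaces.

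In this article we remove the Gorenstein hypothesis for all abelian groups, and indeed for a much larger class of singularities. An effective action of a torus on an affine variety is \emph{good} if some point lies in the closure of every orbit. We consider
\begin{equation}
\label{eqn:class}
\begin{array}{c}
\text{normal affine threefolds $U$ with rational singularities}\\
\text{that admit a good action of a two-dimensional torus.}
\end{array}
\end{equation}
This class contains every affine toric threefold with a torus-fixed point. It also contains $\Aff^3_\kk/G$ for every finite subgroup $G\subset\GL(3,\kk)$ that acts reducibly, because the scalars on two complementary invariant subspaces commute with $G$. Our main results are the following.

\begin{theorem}
\label{thm:main}
Let $U$ be as in \eqref{eqn:class}; for instance, let $U=\Aff^3_\kk/G$ for a finite abelian subgroup $G\subset \GL(3,\kk)$. There are a projective resolution $X\to U$ and globally generated vector bundles $V_0=\OO_X,V_1,\dots,V_\ell$ on $X$ with the following property. Present $A=\End(\bigoplus_i V_i)$ by a bound quiver $(Q,R)$ with vertices $0,\dots,\ell$. Then $X$ is isomorphic to the fine moduli space $\mathcal{M}_\vartheta(Q,R)$ of those representations of dimension vector $(\rank V_i)_i$ that are generated at the vertex $0$, and the tautological bundle is $\sV=\bigoplus_i V_i$.
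\end{theorem}

\begin{theorem}
\label{thm:mainderived}
The resolution and the bundles in Theorem~\ref{thm:main} can be chosen so that $\sV$ is a tilting bundle. Thus $A$ has finite global dimension, and
\[
\mathbf{R}\Gamma(X,\sV\otimes -)\colon D^b\big(\Coh(X)\big)\longrightarrow D^b\big(\modA\big)
\]
is an equivalence. If $U$ is toric, then $X$ can also be chosen to dominate any given toric variety that is proper and birational over $U$.
\end{theorem}

\begin{corollary}
\label{cor:iff}
A normal affine threefold with a good action of a two-dimensional torus has a projective resolution with a tilting bundle if and only if its singularities are rational.
\end{corollary}

To my knowledge, the existence of a resolution with a tilting bundle was not previously known even for general cyclic quotient singularities of dimension three.

The proof combines a geometric construction with a homological one. On the geometric side, we produce a resolution that factors as a tower of morphisms with fibres of dimension at most one. The starting point is the toric resolution of Fujiki~\cite{Fujiki} and Oka~\cite{Oka}. Some of its steps extract a weighted projective plane from a point. Blowing up over a general \emph{affine} curve that meets this plane transversally turns it into a ruled surface, which can then be contracted in two stages.

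On the homological side, we carry a relative tilting bundle down the tower, one step at a time. Ampleness alone does not achieve this, since twisting a bundle by a line bundle leaves its self-extensions unchanged. We therefore order the summands, and we attach to each one its sheaf of endomorphisms modulo those that factor through earlier summands. These sheaves are supported on curves. We show that if they have no $H^1$, then universal extensions give a tilting bundle one step further down, whose sheaves again have no $H^1$. The resulting bundle is globally generated, and the moduli description follows from this.

Several ideas are borrowed. Universal extensions were used to build tilting bundles by Van den Bergh~\cite{VDB} and Hille--Perling~\cite{HillePerling}. Working modulo earlier summands is the principle of silting reduction~\cite{IyamaYang}, and our sheaves are relatives of the sheaves of contraction algebras of Donovan--Wemyss~\cite{DonovanWemyss}. Bakhtary~\cite{Bakhtary} has recently shown that tilting bundles extend to blow-ups of smooth projective varieties along smooth centres that have tilting bundles; in our towers the intermediate varieties are singular.

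The resolutions constructed here are in general neither minimal nor toric, and the $V_i$ are not indexed by representations of $G$. We do not know whether the Fujiki--Oka resolution itself always has a tilting bundle. The method does not reach irreducible subgroups of $\GL(3,\kk)$ in general, nor dimensions greater than three.

\medskip
\noindent\textbf{Conventions.}
The field $\kk$ is algebraically closed of characteristic zero. A \emph{contraction} is a projective birational morphism between normal threefolds, each of which is projective over an affine variety. A \emph{curve} is a closed irreducible subvariety of dimension one, so it is either complete or affine. A sheaf $F$ is \emph{$f$-generated} if $f^*f_*F\to F$ is surjective. We write $\modA$ for the category of finitely generated left $A$-modules.

\section{Background}

\subsection{The Fujiki--Oka resolution}
\label{sec:FO}
Let $N$ be a lattice of rank three, let $\sigma\subset N\otimes\QQ$ be a strongly convex cone of dimension three, and let $U_\sigma$ be its affine toric variety. We write $\langle b_1,\dots,b_k\rangle$ for the cone with primitive generators $b_1,\dots,b_k$. The orbit closure of a cone $\rho$ is $\mathbb{V}(\rho)$, and the divisor of a ray with generator $b$ is $D_b$. A cone is \emph{unimodular} if it is generated by part of a basis of $N$.

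We use the following standard facts~\cite{CLS}. A star subdivision defines a projective morphism, for which the negative of the divisor of the subdividing ray is $\QQ$-Cartier and relatively ample. A projective birational toric morphism $f$ satisfies $R^if_*\OO=0$ for $i>0$. A line bundle is $f$-generated if it has nonnegative degree on every invariant curve contracted by $f$. Finally, the fibres of $f$ have dimension at most one if no new ray meets the interior of a three-dimensional cone.

We now recall the construction of \cite{Fujiki,Oka} in the form that we need; see also~\cite{Sato}. Fix the generator $u$ of a ray of $\sigma$. Call a simplicial subdivision of $\sigma$ \emph{adapted} if each maximal cone that is not unimodular has the form
\[
\tau=\langle b_1,b_2,u\rangle\quad\text{with $\langle b_1,b_2\rangle$ unimodular.}
\]
To obtain a first adapted fan $\Sigma_1$, take the star subdivision of $\sigma$ at $u$, and then resolve the two-dimensional faces of $\sigma$ not containing $u$ by further star subdivisions. Every ray of $\Sigma_1$ lies in the boundary of $\sigma$.

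Let $\tau$ as above have multiplicity $r>1$. There is a unique lattice point
\begin{equation}
\label{eqn:w}
w=\tfrac{1}{r}(a_1b_1+a_2b_2+u)\quad\text{with integers }0\leq a_1,a_2<r.
\end{equation}
The vectors $b_1,b_2,w$ form a basis of $N$, and $U_\tau$ is the quotient singularity of type $\frac{1}{r}(a_1,a_2,1)$. Since $u$ is primitive, we have $\gcd(a_1,a_2,r)=1$. We say that $\tau$ has \emph{type I} if $a_1a_2\neq0$, and \emph{type II} otherwise.

A \emph{step of type I} is the star subdivision of a cone of type I at $w$. It replaces $\tau$ by the cones $\langle b_1,b_2,w\rangle$, $\langle w,b_2,u\rangle$ and $\langle b_1,w,u\rangle$, of multiplicities $1$, $a_1$ and $a_2$. The new fan is adapted. Multiplicities decrease, so after finitely many steps no cone of type I remains.

Now let $\tau$ have type II, say $a_2=0$. The only two-dimensional face of $\tau$ that is not unimodular is $\rho=\langle b_1,u\rangle$. It has multiplicity $r$, and it determines $w$. Any other maximal cone containing $\rho$ is of type II with the same point $w$. A \emph{step of type II} is the star subdivision at $w\in\rho$. It replaces $\tau$ by the unimodular cone $\langle b_1,b_2,w\rangle$ and the cone $\langle w,b_2,u\rangle$ of multiplicity $a_1<r$. The latter is the product of $\langle w,u\rangle$ with a ray, so it is not of type I. Hence finitely many steps of type II lead to a smooth fan.

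Altogether we obtain adapted fans $\Sigma_1,\dots,\Sigma_m$, whose toric varieties form a sequence
\begin{equation}
\label{eqn:FO}
W_m\longrightarrow\cdots\longrightarrow W_1\longrightarrow U_\sigma
\end{equation}
with $W_m$ smooth.

\begin{example}
\label{ex:7}
For the singularity of type $\frac17(2,3,1)$, take $u=(0,0,1)$. The first step inserts $\frac17(2,3,1)$ and leaves points of type $\frac12(1,1,1)$ and $\frac13(2,2,1)$. Two more steps of type I insert $\frac17(1,5,4)$ and $\frac17(6,2,3)$. A complete curve of $A_1$ singularities remains, and one step of type II resolves it by inserting $\frac17(3,1,5)$.
\end{example}

\subsection{Tilting bundles}
\label{sec:tilting}
A vector bundle $F$ on a variety $X$ is \emph{tilting} if $\Ext^i(F,F)=0$ for $i>0$ and if $F$ \emph{generates}, meaning that $\mathbf{R}\!\Hom(F,\sG)=0$ implies $\sG=0$ for $\sG\in D_{\mathrm{qc}}(X)$. The dual of a tilting bundle is tilting. Suppose that $X$ is smooth and projective over an affine variety, and set $A=\End(F)$. By \cite[Theorem~7.6]{HilleVDB}, the algebra $A$ has finite global dimension and $\mathbf{R}\Gamma(X,F\otimes-)$ is an equivalence from $D^b(\Coh(X))$ to $D^b(\modA)$.

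Given a morphism $g\colon X\to Y$, we say that $F$ is \emph{tilting over $Y$} if it is tilting on the preimage of every affine open subset of $Y$. To check generation we use the following result.

\begin{lemma}[{\cite[Lemma~3.2.2]{VDB}}]
\label{lem:generate}
Let $Y$ be projective over a Noetherian affine scheme, with fibres of dimension at most one. If $L$ is an ample and globally generated line bundle on $Y$, then $\OO_Y\oplus L$ generates.
\end{lemma}

\subsection{Moduli of representations generated at a vertex}
\label{sec:moduli}
Let $X$ be projective over an affine variety, and let $\sV=\bigoplus_{0\leq i\leq\ell}V_i$ be a sum of nonzero vector bundles with $V_0=\OO_X$. The $\kk$-algebra $A=\End(\sV)$ is finitely generated. A choice of generators, each lying in some $\Hom(V_i,V_j)$, gives a presentation $A\cong\kk Q/R$ by a finite quiver $Q$ with vertices $0,\dots,\ell$ and an ideal of relations $R$. We compose paths as functions, so that representations of the bound quiver $(Q,R)$ are left $A$-modules.

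Set $\alpha_i=\rank V_i$, and define a weight by $\vartheta_i=1$ for $i\neq0$ and $\vartheta_0=-\sum_{i\neq0}\alpha_i$. Since $\alpha_0=1$, a representation of dimension vector $\alpha$ is $\vartheta$-semistable if and only if it is generated by its component at $0$, and it is then $\vartheta$-stable. By King~\cite[Proposition~5.3]{King}, these representations have a fine moduli scheme $\mathcal{M}_\vartheta(Q,R)$. We normalise its tautological bundle so that the summand at $0$ is trivial. The tangent space at a representation $S$ is $\Ext^1_A(S,S)$.

\section{Resolution via a tower of curve contractions}
\label{sec:tower}

\subsection{Admissible contractions}
The following definition isolates what the homological argument requires. It imposes nothing further over affine curves, and we exploit this freedom below.

\begin{definition}
\label{def:admissible}
Let $f\colon Y\to Z$ be a contraction whose fibres have dimension at most one, with $R^1f_*\OO_Y=0$. We call $f$ \emph{admissible} if one of the following holds:
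\begin{enumerate}
\item[\one] $f$ is an isomorphism over the generic point of every complete curve in $Z$;
\item[\two] there is exactly one complete curve $C\subset Z$ over whose generic point $\eta$ the map $f$ is not an isomorphism, we have $C\cong\PP^1$, and there is an $f$-generated line bundle $L$ on $Y$ such that $L$ is ample over $\Spec\OO_{Z,\eta}$, the stalk $(R^1f_*L^{-1})_\eta$ is zero, and the image of
\[
(f_*L)_\eta\otimes(f_*L^{-1})_\eta\longrightarrow\OO_{Z,\eta}
\]
contains the maximal ideal.
\end{enumerate}
A \emph{tower} is a composite of finitely many admissible contractions.
\end{definition}

For example, the blow-up of a smooth threefold along a smooth curve is admissible if the curve is affine or rational. In case \two\ one takes $L=\OO(-E)$, where $E$ is the exceptional divisor. The aim of this section is to prove the next result.

\begin{theorem}
\label{thm:tower}
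Every threefold $U$ as in \eqref{eqn:class} has a resolution $X\to U$ that is a tower. If $U$ is toric, then $X$ can be chosen to dominate any given toric variety that is proper and birational over $U$.
\end{theorem}

The conditions at $\eta$ will be supplied by a calculation on a toric surface.

\begin{lemma}
\label{lem:surface}
Let $\rho=\langle b,u\rangle$. Suppose that $b,w$ is a basis of the lattice points in the span of $\rho$, and that $u=rw-db$ with $0<d<r$. Let $f\colon Y\to U_\rho$ be the star subdivision at $w$. Then $L=\OO_Y(D_b)$ satisfies the three conditions of Definition~\ref{def:admissible}\two\ at the generic point $\eta$ of $\mathbb{V}(\rho)$.
\end{lemma}

\begin{proof}
After splitting off a factor $\kk^\times$, we may assume that $U_\rho$ is the surface $\Spec\kk[x,z]^{\mu_r}$, where $x$ and $z$ have weights $d$ and $1$. The divisor $D_b=\Spec\kk[z^r]$ is the strict transform of $x=0$. It lies in the smooth locus of $Y$ and meets the exceptional curve $D_w$ once, so $L$ is ample. Restriction $H^0(\OO_Y)\to H^0(\OO_{D_b})$ is surjective and $H^1(\OO_Y)=0$, so $H^1(L^{-1})=0$.

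The rational functions $1$ and $z^d/x$ are sections of $L$, and every invariant monomial divisible by $x$ is a section of $L^{-1}$. Hence the image of multiplication contains all such monomials, together with $z^r=(z^d/x)\cdot xz^{r-d}$. These elements generate the maximal ideal.
\end{proof}

\begin{lemma}
\label{lem:typeII}
Every step of type II is an admissible contraction.
\end{lemma}

\begin{proof}
The new ray lies in $\rho=\langle b_1,u\rangle$, so the fibres have dimension at most one and the map is an isomorphism away from $\mathbb{V}(\rho)$. If this curve is affine we are done. Otherwise it is $\PP^1$, and we take $L=\OO(D_{b_1})$. No cone of the new fan contains both $b_1$ and $u$, so every cone containing $b_1$ is unimodular and $D_{b_1}$ is Cartier. No contracted invariant curve lies in $D_{b_1}$, so $L$ is relatively generated. Now apply Lemma~\ref{lem:surface} with $d=a_1$.
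\end{proof}

\subsection{Factoring a weighted blow-up}
\label{sec:typeI}
Let $W'\to W$ be a step of type I, with $\tau$ and $w$ as in \eqref{eqn:w}. It contracts the surface $D_w$ to the torus-fixed point $p\in U_\tau$, so it is not admissible. Write $U_\tau=\Spec\kk[x,y,z]^{\mu_r}$, where the weights of $x,y,z$ are $a_1,a_2,1$. For $c=(c_1,c_2)\in(\kk^\times)^2$, the formula
\[
\phi_c(x,y,z)=(x+c_1z^{a_1},\;y+c_2z^{a_2},\;z)
\]
defines an automorphism of $U_\tau$. It is homogeneous for the weights $(a_1,a_2,1)$, so it lifts to the weighted blow-up of $U_\tau$, which is the preimage of $U_\tau$ in $W'$. The chart of $\langle b_1,b_2,w\rangle$ is an affine space with coordinates $x/z^{a_1}$, $y/z^{a_2}$, $z^r$, and there the lift is translation by $(c_1,c_2,0)$.

Let $\Gamma_0=\mathbb{V}(\langle b_1,b_2\rangle)\subset U_\tau$ be the image of the $z$-axis, and set $\Gamma_c=\phi_c(\Gamma_0)$. The closure of $\Gamma_0$ in $W$ may well be complete. By contrast, $\Gamma_c\setminus\{p\}$ is a coset in the dense torus of the one-parameter subgroup defined by $w$. Some character in $\sigma^\vee$ is positive on $w$, and it is a regular function on $W$ with a pole at the missing point of $\Gamma_c\cong\Aff^1$. Therefore $\Gamma_c$ is a closed affine curve in $W$. Its strict transform $\Gamma'_c\subset W'$ meets the toric boundary at a single point, which lies in the open orbit of $D_w$.

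\begin{proposition}
\label{prop:typeI}
There is a composite $\widetilde{W}\to W'$ of blow-ups along smooth curves lying over $\Gamma'_c$ such that $\widetilde{W}\to W$ factors into two admissible contractions
\[
\widetilde{W}\longrightarrow\overline{W}\longrightarrow W.
\]
Both are isomorphisms over $W\setminus\Gamma_c$.
\end{proposition}

\begin{proof}
Put $d=\gcd(a_1,a_2)$ and $v=(a_1b_1+a_2b_2)/d$, so that
\begin{equation}
\label{eqn:v}
u=rw-dv,\qquad 0<d<r.
\end{equation}
We define two subdivisions of $\tau$. The fan $\overline{\Delta}$ is the star subdivision at $v$. To obtain $\widetilde{\Delta}$, take the star subdivision at $w$, and then subdivide $\langle b_1,b_2\rangle$ by repeatedly inserting the sum of two adjacent generators until $v$ appears. Each insertion is the blow-up of a smooth curve in a smooth chart. By \eqref{eqn:v} we have $w\in\langle v,u\rangle$, so $\widetilde{\Delta}$ refines $\overline{\Delta}$.

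Both fans define modifications of $U_\tau$ that are isomorphisms away from $\Gamma_0$. After composing with $\phi_c$, they are isomorphisms away from $\Gamma_c$. Since $\Gamma_c$ is closed in $W$, we may glue them to $W\setminus\Gamma_c$, and this gives $\widetilde{W}\to\overline{W}\to W$. Both varieties arise from $W$ by blowing up ideals cosupported over $\Gamma_c$, so the morphisms are projective. Because $\phi_c$ lifts to the weighted blow-up, $\widetilde{W}$ is obtained from $W'$ by blowing up smooth curves over $\Gamma'_c$.

Locally on the target, each of the two morphisms is toric, and no new ray meets the interior of a maximal cone. Hence each has fibres of dimension at most one and vanishing higher direct images of $\OO$. The map $\overline{W}\to W$ is admissible because $\Gamma_c$ is affine.

The map $f\colon\widetilde{W}\to\overline{W}$ is an isomorphism away from the three curves given by the cones $\langle b_1,v\rangle$, $\langle b_2,v\rangle$ and $\langle v,u\rangle$ of $\overline{\Delta}$. The first two dominate $\Gamma_c$ and so are affine, while the third is $\PP^1$. Every cone of $\widetilde{\Delta}$ containing $v$ is unimodular, so $L=\OO(D_v)$ is a line bundle on $\widetilde{W}$. The invariant curves contracted by $f$ correspond to the cones $\langle w,b\rangle$, where $b\neq v$ generates a ray in $\langle b_1,b_2\rangle$. None of them lies in $D_v$, so $L$ is $f$-generated. The remaining conditions follow from \eqref{eqn:v} and Lemma~\ref{lem:surface}.
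\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower} for toric $U$]
We follow the sequence \eqref{eqn:FO}. By induction we construct contractions $X_k\to W_k$, and finite unions of curves $\Xi_k\subset W_k$, with these properties: the set $\Xi_k$ meets no invariant curve; the map $X_k\to W_k$ is a composite of blow-ups along smooth curves over $\Xi_k$; and $X_k\to U$ is a tower. The map $W_1\to U$ has fibres of dimension at most one and $U$ contains no complete curve, so we begin with $X_1=W_1$ and $\Xi_1=\emptyset$.

If $W_{k+1}\to W_k$ has type II, then it is an isomorphism near $\Xi_k$. Let $X_{k+1}=X_k\times_{W_k}W_{k+1}$, and let $\Xi_{k+1}$ be the preimage of $\Xi_k$. The two modifications of $W_k$ have disjoint centres, so $X_{k+1}\to X_k$ is admissible by Lemma~\ref{lem:typeII}.

If $W_{k+1}\to W_k$ has type I, choose $c$ so that $\Gamma_c$ is disjoint from $\Xi_k$. A general $c$ will do, because the cosets $\Gamma_c\setminus\{p\}$ form a two-dimensional family of disjoint curves. Let $X_{k+1}=X_k\times_{W_k}\widetilde{W}$, and let $\Xi_{k+1}$ be the union of $\Gamma'_c$ with the preimage of $\Xi_k$. The centres are again disjoint, so Proposition~\ref{prop:typeI} factors $X_{k+1}\to X_k$ into two admissible contractions.

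Since $W_m$ is smooth, $X_m$ is the required resolution. For the last statement, the theorem of De Concini--Procesi~\cite[Theorem~2.4]{DCP} shows that a suitable sequence of blow-ups of $W_m$ along invariant curves dominates the given toric variety. These blow-ups are admissible and their centres avoid $\Xi_m$, so we append them in the same way as steps of type II.
\end{proof}

\begin{example}
For type $\frac1r(1,1,1)$, the variety $W'$ is the total space of $\OO_{\PP^2}(-r)$ and $\Gamma'_c$ is a fibre. Blowing up this fibre turns the zero section into the ruled surface $\mathbb{F}_1$. The variety $\overline{W}$ is obtained by contracting the ruling, and it has a $\PP^1$ of singularities of type $\frac1r(1,1)$.

In Example~\ref{ex:7}, the first step has $v=(2,3,0)$, which is reached through $(1,1,0)$ and $(1,2,0)$. Each of the other two steps of type I requires one blow-up. Thus $X$ is obtained from the Fujiki--Oka resolution by blowing up five affine curves, and it is a tower of seven admissible contractions.
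\end{example}

\subsection{Actions of a two-dimensional torus}
Let $U$ be as in \eqref{eqn:class}, with torus $T$. We recall the description of Altmann--Hausen~\cite{AltmannHausen}, as presented in \cite[Sections~1--3]{LiendoSuss}. There are a smooth projective curve $B$, a strongly convex two-dimensional cone $\delta$, and a polyhedral divisor $\mathfrak{D}$ on $B$ with tail cone $\delta$, such that
\[
\widetilde{U}=\Spec_B\bigoplus_{\chi\in\delta^\vee}\OO_B(\mathfrak{D}(\chi))
\]
admits a proper birational $T$-equivariant morphism $\pi\colon\widetilde{U}\to U$. Here $\chi$ runs over the characters of $T$ in $\delta^\vee$. Since $U$ has rational singularities, we have $R^1\pi_*\OO_{\widetilde{U}}=0$ and $B\cong\PP^1$.

Choose a finite set $B_0\subset B$ that contains the support of $\mathfrak{D}$ and has at least three points. For $q\in B_0$, put $S_q=B_0\setminus\{q\}$, and choose a coordinate $t$ on $B$ with its zero at $q$ and its pole in $S_q$. Let $\sigma_q$ be the three-dimensional cone spanned by $\delta\times\{0\}$ and $\mathfrak{D}_q\times\{1\}$, and identify $t$ with the last coordinate character. Then the part of $\widetilde{U}$ over $B\setminus S_q$ is the open subset $t\notin S_q$ of the toric threefold $U_{\sigma_q}$. Subdivisions of the cones $\sigma_q$ that agree on the common face $\delta$ therefore glue to a $T$-equivariant modification of $\widetilde{U}$.

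\begin{proof}[Proof of Theorem~\ref{thm:tower} in general]
The map $\widetilde{U}\to U\times B$ is affine and proper, hence finite. So $\pi$ is projective with fibres of dimension at most one, and it is admissible because $U$ is affine.

Let $u$ generate a ray of $\delta$, and carry out the construction of Section~\ref{sec:FO} with this $u$ in all of the cones $\sigma_q$. The initial adapted fans leave $\delta$ undivided. The resulting contraction $W_1\to\widetilde{U}$ is an isomorphism away from finitely many fibres of $\widetilde{U}\to B$. These fibres are affine, so the contraction is admissible.

Next perform all steps of type I, and then all steps of type II. A step of type II with $\rho\not\subset\delta$ has its centre in one fibre over $B$, and Lemma~\ref{lem:typeII} applies as it stands. A step with $\rho\subset\delta$ is performed in every $\sigma_q$ simultaneously. Its centre is a section over $B\cong\PP^1$. The divisors $D_{b_1}$ of the charts glue to a Cartier divisor, so the proof of Lemma~\ref{lem:typeII} applies here too.

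It remains to choose the auxiliary curve for a step $W'\to W$ of type I in $\sigma_q$. The vector $w$ is interior to $\sigma_q$, so $t$ is nonconstant on $\Gamma_c$. Let $\Gamma$ be the part of $\Gamma_c$ over $B\setminus S_q$. Every point at infinity of $\Gamma$ lies over $S_q$, but $\Gamma$ need not be closed in $W$. To correct this, choose
\begin{itemize}
\item a rational function $\psi$ on $B$ whose set of zeros and poles is exactly $S_q$;
\item nonzero homogeneous regular functions $e_1,e_2$ on $U$, of weights $\chi_1,\chi_2$, and a one-parameter subgroup $\lambda$ of $T$ with $\langle\chi_1,\lambda\rangle>0>\langle\chi_2,\lambda\rangle$.
\end{itemize}
The $T$-valued function $\lambda\circ\psi$ defines an automorphism $\Psi$ of the part of $W$ over $B\setminus S_q$. It preserves the toric charts and lifts to $W'$. We have $e_i\circ\Psi^n=\psi^{n\langle\chi_i,\lambda\rangle}e_i$. Moreover $e_i$ is not identically zero on $\Gamma$, since it is the product of a character and a nonzero function of $t$. For $n\gg0$, each point at infinity of $\Psi^n(\Gamma)$ is therefore a pole of $e_1$ or of $e_2$. Thus $\Psi^n(\Gamma)$ is a closed affine curve in $W$.

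Translation by $T$ preserves this property and amounts to changing $c$. Away from $p$, the curve lies in the locus where $T$ acts freely, and all of the auxiliary curves are quasi-finite over $B$. So a general translate is disjoint from the earlier auxiliary curves. Its strict transform meets no invariant curve of any chart. The proof of Proposition~\ref{prop:typeI} now applies with $\Psi^n\circ\phi_c$ in place of $\phi_c$, and the induction is the same as in the toric case.
\end{proof}

\section{Tilting bundles on towers}
\label{sec:bundle}

This section is independent of toric geometry. Its purpose is to prove the following.

\begin{theorem}
\label{thm:tilting}
Let $X\to U$ be a tower with $U$ affine. Then $X$ has a globally generated tilting bundle that contains $\OO_X$ as a direct summand.
\end{theorem}

\subsection{Sheaves of stable endomorphisms}
Let $g\colon X\to Y$ be a contraction. Let $F$ and $P$ be vector bundles on $X$, where $\OO_X$ is a summand of $P$. Define a coherent sheaf of $\OO_Y$-algebras
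\[
\sB_Y(F\,|\,P):=\operatorname{coker}\Big(g_*\sHom(P,F)\otimes g_*\sHom(F,P)\longrightarrow g_*\sHom(F,F)\Big).
\]
It vanishes wherever $g$ is an isomorphism, so its support has dimension at most one. It does not change when $F$ is twisted by a line bundle from $Y$.

\begin{lemma}
\label{lem:curves}
Let $\sG$ be a coherent sheaf on $Y$ whose support has dimension at most one.
\begin{enumerate}
\item[\one] If the support contains no complete curve, then $H^1(Y,\sG)=0$.
\item[\two] If $H^1(Y,\sG)=0$, then the same holds for every quotient of $\sG$. Moreover, $H^1(Z,f_*\sG)=0$ and $R^1f_*\sG=0$ for every contraction $f\colon Y\to Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
In \one\ the support is affine. For \two, note that $H^2$ vanishes on sheaves with support of dimension at most one. This gives the statement on quotients, and it shows that the Leray sequence
\[
0\longrightarrow H^1(Z,f_*\sG)\longrightarrow H^1(Y,\sG)\longrightarrow H^0(Z,R^1f_*\sG)\longrightarrow0
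\]
is exact. The result follows because $R^1f_*\sG$ has finite support.
\end{proof}

\begin{definition}
\label{def:good}
A \emph{tilting sequence over $Y$} is a sequence $F_0=\OO_X,F_1,\dots,F_s$ of $g$-generated vector bundles on $X$ such that $\bigoplus_iF_i$ is tilting over $Y$, and
\[
H^1\big(Y,\sB_Y(F_i\,|\,F_0\oplus\dots\oplus F_{i-1})\big)=0\quad\text{for }1\leq i\leq s.
\]
\end{definition}

The single bundle $\OO_X$ is a tilting sequence over $X$. Theorem~\ref{thm:tilting} therefore follows by induction from the next statement.

\begin{proposition}
\label{prop:descend}
Let $g\colon X\to Y$ be a contraction and let $f\colon Y\to Z$ be an admissible contraction. If $X$ has a tilting sequence over $Y$, then it has a tilting sequence over $Z$.
\end{proposition}

For the rest of this section we fix $g$ and $f$ as in the proposition, together with a tilting sequence $F_0,\dots,F_s$ over $Y$. Put $h=f\circ g$, $F_\bullet=\bigoplus_iF_i$ and $\sA=g_*\sHom(F_\bullet,F_\bullet)$.

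Let $\mathcal{P}$ be the category of vector bundles on $X$ that are, locally over $Y$, summands of sums of copies of $F_\bullet$. For $P,F\in\mathcal{P}$ we have $R^ig_*\sHom(P,F)=0$ for $i>0$. Thus an extension of two objects of $\mathcal{P}$ splits locally over $Y$, and it lies in $\mathcal{P}$. The functor $g_*\sHom(F_\bullet,-)$ identifies $\mathcal{P}$ with the category of locally projective coherent right $\sA$-modules, and we use the same letter for a bundle and its module.

For $P\in\mathcal{P}$ and a coherent right $\sA$-module $M$, set
\[
\sH(P,M):=\sHom_{\sA}(P,M),\qquad\sE^i(P,M):=R^if_*\sH(P,M).
\]
The functor $\sH(P,-)$ is exact. The fibres of $f$ have dimension at most one, so $\sE^i=0$ for $i\geq2$ and \emph{the functor $\sE^1(P,-)$ is right exact}. For $F\in\mathcal{P}$ we have $\sE^i(P,F)=R^ih_*\sHom(P,F)$.

Finally, let $\tr_PM\subseteq M$ be the image of the evaluation map $\sH(P,M)\otimes_{\OO_Y}P\to M$. Then
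\begin{equation}
\label{eqn:trace}
\sH(P,\tr_PM)=\sH(P,M),\qquad\sH(P,M/\tr_PM)=0,\qquad\sH(F,F/\tr_PF)=\sB_Y(F\,|\,P).
\end{equation}

\subsection{Adjoining one bundle}

\begin{lemma}
\label{lem:adjoin}
Let $P,F\in\mathcal{P}$, where $\OO_X$ is a summand of $P$ and $\sE^1(P,P)=0$. Assume that
\begin{enumerate}
\item[\one] $\sE^1(P,F)=0$;
\item[\two] locally over $Z$, the module $\tr_PF$ is a quotient of a sum of copies of $P$;
\item[\three] $H^1(Y,\sB_Y(F\,|\,P))=0$.
\end{enumerate}
Then there are a line bundle $\Lambda$ on $Z$ and an exact sequence
\begin{equation}
\label{eqn:extension}
0\longrightarrow(P\otimes h^*\Lambda)^{\oplus k}\longrightarrow F'\longrightarrow F\longrightarrow0
\end{equation}
such that $\sE^1(P\oplus F',P\oplus F')=0$. Moreover, there is a natural surjection
\begin{equation}
\label{eqn:comparison}
\sB_Z(F'\,|\,P)\longrightarrow f_*\sB_Y(F\,|\,P).
\end{equation}
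If $P$ and $F$ are $h$-generated, then so is $F'$.
\end{lemma}

\begin{proof}
Choose $\Lambda$ so ample that $\sE^1(F,P)\otimes\Lambda$ is globally generated and $H^2(Z,\sE^0(F,P)\otimes\Lambda)=0$. By the Leray spectral sequence, a finite set of generating sections lifts to $\Ext^1_X(F,P\otimes h^*\Lambda)$. These classes define \eqref{eqn:extension}.

Apply $\sE^\bullet(-,P)$ to this sequence. The connecting map onto $\sE^1(F,P)$ is surjective by construction, so $\sE^1(F',P)=0$. Applying $\sE^\bullet(P,-)$ and using \one\ gives $\sE^1(P,F')=0$.

The sequence \eqref{eqn:extension} splits locally over $Y$. Hence $\tr_PF'$ is an extension of $\tr_PF$ by $(P\otimes h^*\Lambda)^{\oplus k}$, and
\[
\sH(F',F'/\tr_PF')=\sB_Y(F'\,|\,P)\cong\sB_Y(F\,|\,P).
\]
By \two\ and the right exactness of $\sE^1(F',-)$, we obtain $\sE^1(F',\tr_PF')=0$. By \three\ and Lemma~\ref{lem:curves}, we obtain $\sE^1(F',F'/\tr_PF')=0$. Therefore $\sE^1(F',F')=0$, and the sequence
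\begin{equation}
\label{eqn:kernel}
0\longrightarrow\sE^0(F',\tr_PF')\longrightarrow\sE^0(F',F')\longrightarrow f_*\sB_Y(F\,|\,P)\longrightarrow0
\end{equation}
is exact. An endomorphism that factors through $P$ has its image in $\tr_PF'$, so \eqref{eqn:kernel} induces \eqref{eqn:comparison}. The last assertion holds because $R^1h_*P=0$, this sheaf being a summand of $\sE^1(P,P)$.
\end{proof}

\begin{remark}
\label{rem:twist}
Let $H$ be an ample line bundle on $Y$. For any $F\in\mathcal{P}$, conditions \one\ and \two\ hold for $F\otimes g^*H^n$ when $n\gg0$. Indeed, $\sH(P,F)\otimes H^n$ is then globally generated and has no higher direct images. Condition \three\ is unaffected by the twist.
\end{remark}

To continue the induction we must control the kernel of \eqref{eqn:comparison} along complete curves. Let $\eta$ be the generic point of a curve in $Z$, and make the base change to $\Spec\OO_{Z,\eta}$. We say that $P\in\mathcal{P}$ is \emph{saturated at $\eta$} if, after this base change, every coherent $\sA$-module $M$ with $\sE^0(P,M)=\sE^1(P,M)=0$ satisfies $\sH(P,M)=0$. This is automatic when $f$ is an isomorphism over $\eta$.

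\begin{lemma}
\label{lem:saturated}
In the situation of Lemma~\ref{lem:adjoin}, suppose that $P$ is saturated at $\eta$. Then $P\oplus F'$ is saturated at $\eta$, and \eqref{eqn:comparison} is an isomorphism at $\eta$.
\end{lemma}

\begin{proof}
We work over $\Spec\OO_{Z,\eta}$ throughout. The support of $\sB_Y(F'\,|\,P)$ has dimension at most one in $Y$, so after base change it consists of finitely many closed points. If $\sH(P,M)=0$, then $\sH(F',M)$ is a module over $\sB_Y(F'\,|\,P)$ and is supported at these points. Consequently,
\begin{equation}
\label{eqn:finite}
\sH(P,M)=0\quad\Longrightarrow\quad\sE^1(F',M)=0.
\end{equation}
For such $M$, the vanishing of $\sE^0(F',M)$ also forces $\sH(F',M)=0$. This proves that $P\oplus F'$ is saturated.

Next let $M$ be a coherent module with $\sE^1(P,M)=0$. Choose generators of the $\OO_{Z,\eta}$-module $\sE^0(P,M)$. We claim that the resulting map $P^{\oplus n}\to\tr_PM$ is surjective. Let $M'$ be its image and $M''$ its cokernel. We have $\sE^0(P,M')=\sE^0(P,\tr_PM)$ by construction, and $\sE^1(P,M')=0$ by right exactness. Also $\sE^1(P,\tr_PM)=0$ by \eqref{eqn:trace}. Thus $\sE^0(P,M'')=\sE^1(P,M'')=0$, and saturation gives $\sH(P,M'')=0$. But $M''$ is locally a quotient of a sum of copies of $P$, so $M''=0$. This proves the claim.

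Applying the claim to $M=F'$ gives an exact sequence
\[
0\longrightarrow K\longrightarrow P^{\oplus n}\longrightarrow\tr_PF'\longrightarrow0
\]
that remains exact under $\sE^0(P,-)$. Hence $\sE^1(P,K)=0$. The claim for $M=K$ shows that $\tr_PK$ is a quotient of a sum of copies of $P$, so $\sE^1(F',\tr_PK)=0$. By \eqref{eqn:finite} we also have $\sE^1(F',K/\tr_PK)=0$. It follows that $\sE^1(F',K)=0$, so every map $F'\to\tr_PF'$ lifts to $P^{\oplus n}$. In view of \eqref{eqn:kernel}, this says that \eqref{eqn:comparison} is injective.
\end{proof}

\subsection{Descending the tower}

\begin{proof}[Proof of Proposition~\ref{prop:descend}]
We build a sequence of $h$-generated bundles in $\mathcal{P}$, beginning with $\OO_X$. From the second term onwards, the sum $P$ of the bundles constructed so far will satisfy:
\begin{enumerate}
\item[(a)] $\sE^1(P,P)=0$;
\item[(b)] $P$ is saturated at the generic point of every complete curve in $Z$;
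\item[(c)] each term after the first satisfies the vanishing of $H^1$ in Definition~\ref{def:good} over $Z$.
\end{enumerate}

\smallskip
\noindent Step 1: \emph{the line bundle $L$.} In case \two\ of Definition~\ref{def:admissible}, let $L$, $C$ and $\eta$ be as given there. In case \one\ put $L=\OO_Y$. The hypotheses of Lemma~\ref{lem:adjoin} hold for $P=\OO_X$ and $F=g^*L$, because $R^1f_*\OO_Y=0$, the bundle $L$ is $f$-generated, and $\sB_Y(g^*L\,|\,\OO_X)=0$. The resulting extension $L'$ is our second term, and (a) holds.

Condition (b) needs checking only at $\eta$ in case \two. There the extension splits, since $(R^1f_*L^{-1})_\eta=0$. Suppose that $\sE^\bullet(\OO_X\oplus L',M)=0$ over $\Spec\OO_{Z,\eta}$, and put $\sG=\sH(\OO_X,M)$. Then $\mathbf{R}\!\Hom(\OO_Y\oplus L,\sG)=0$, so $\sG=0$ by Lemma~\ref{lem:generate}. Hence $\sH(\OO_X\oplus L',M)=0$, as required.

For (c), put $\sB=\sB_Z(L'\,|\,\OO_X)$. This sheaf vanishes wherever $f$ is an isomorphism. If its support contains no complete curve, we apply Lemma~\ref{lem:curves}\one. Otherwise the only such curve is $C$. By the splitting above, $\sB_\eta$ is the quotient of $\OO_{Z,\eta}$ by the image of $(f_*L)_\eta\otimes(f_*L^{-1})_\eta$, so it is the residue field at $\eta$. Let $\sB_0\subseteq\sB$ be the image of $\OO_Z$. Then $\sB_0$ surjects onto $\OO_C$. Neither the kernel of this map nor $\sB/\sB_0$ has a complete curve in its support. Since $H^1(\OO_C)=0$, we conclude that $H^1(Z,\sB)=0$.

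\smallskip
\noindent Step 2: \emph{two twists of each $F_i$.} Fix a very ample line bundle $H$ on $Y$. For $i=0,1,\dots,s$ in turn, we perform the following operation twice. With $P$ the sum of the bundles constructed so far, apply Lemma~\ref{lem:adjoin} to $F=F_i\otimes g^*H^n$ for some $n\gg0$, and append $F'$ to the sequence. We choose the second exponent $n'_i$ to be larger than the first exponent $n_i$.

Let us check that the lemma applies. Conditions \one\ and \two\ hold by Remark~\ref{rem:twist}. The bundle $F$ is $h$-generated for $n\gg0$ because $F_i$ is $g$-generated. Locally over $Y$, the bundle $P$ contains $\OO_X$ and every $F_j$ with $j<i$ as summands. Hence $\sB_Y(F\,|\,P)$ is zero if $i=0$, and it is a quotient of $\sB_Y(F_i\,|\,F_0\oplus\dots\oplus F_{i-1})$ if $i>0$. This gives \three.

Lemmas~\ref{lem:adjoin} and~\ref{lem:saturated} show that (a) and (b) persist. They also show that the surjection \eqref{eqn:comparison} has a kernel whose support contains no complete curve. By Lemma~\ref{lem:curves}, both this kernel and $f_*\sB_Y(F\,|\,P)$ have vanishing $H^1$. Thus $H^1(Z,\sB_Z(F'\,|\,P))=0$, which is (c).

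\smallskip
\noindent Step 3: \emph{generation.} Let $P$ be the sum of the whole sequence. By (a), it remains only to prove that $P$ generates over each affine open subset of $Z$. Replace $Z$ by such a subset, and let $\sG\in D_{\mathrm{qc}}(X)$ satisfy $\mathbf{R}\!\Hom(P,\sG)=0$. Every line bundle on $Z$ is now a summand of a trivial bundle. So the sequences \eqref{eqn:extension} show that $\sG_i=\mathbf{R}g_*(F_i^\vee\otimes\sG)$ satisfies
\[
\mathbf{R}\!\Hom(H^{n_i}\oplus H^{n'_i},\sG_i)=0\quad\text{for }0\leq i\leq s.
\]
Lemma~\ref{lem:generate}, applied to $H^{n'_i-n_i}$, gives $\sG_i=0$ for all $i$. Since $F_\bullet$ is tilting over $Y$, we obtain $\sG=0$. This completes the proofs of Proposition~\ref{prop:descend} and Theorem~\ref{thm:tilting}.
\end{proof}

\section{The resolution as a fine moduli space}

It remains to recover $X$ from the endomorphism algebra. The comparison of tangent spaces below is that of Bergman--Proudfoot~\cite{BergmanProudfoot}. The argument that excludes further components adapts the proof of connectedness of the $G$-Hilbert scheme in \cite[Section~8]{BKR}.

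\begin{proposition}
\label{prop:moduli}
Let $X\to U$ be a projective resolution of an affine threefold, and let $H$ be an ample line bundle on $X$. Let $\sV=\bigoplus_{0\leq i\leq\ell}V_i$ be a globally generated tilting bundle with $V_0=\OO_X$. Assume that the classes of $H$ and $H^2$ in $K_0(X)$ lie in the span of the classes of the $V_i$. Then $X\cong\mathcal{M}_\vartheta(Q,R)$, and $\sV$ is the tautological bundle.
\end{proposition}

\begin{proof}
The equivalence $\Phi=\mathbf{R}\Gamma(X,\sV\otimes-)$ takes the skyscraper sheaf $\OO_x$ of a closed point to the fibre $\sV|_x$. This module is generated at the vertex $0$, because each $V_i$ is globally generated. So $\sV$ is a family of $\vartheta$-stable representations, and it is the pullback of the tautological bundle under a morphism $\varphi\colon X\to\mathcal{M}_\vartheta(Q,R)$.

Since $\Phi$ is an equivalence, $\varphi$ is injective on closed points. Its differential at $x$ is the isomorphism
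\[
\Ext^1_X(\OO_x,\OO_x)\longrightarrow\Ext^1_A(\sV|_x,\sV|_x)
\]
induced by $\Phi$. The completed local ring at $\varphi(x)$ therefore has embedding dimension three, and it surjects onto the regular three-dimensional ring $\widehat{\OO}_{X,x}$. This surjection must be an isomorphism. Hence $\varphi$ is an open immersion.

Suppose that a $\vartheta$-stable representation $S$ of dimension vector $\alpha$ lies outside the image, and write $S=\Phi(E)$. The functor $\Phi$ is linear over $\OO(U)$ and $S$ has finite dimension, so $E$ is supported over a finite subset of $U$. There are no nonzero maps between nonisomorphic $\vartheta$-stable representations. Thus for every closed point $x$ we have
\[
\Hom(E,\OO_x[i])=0=\Hom(\OO_x,E[i])\quad\text{for }i\leq0.
\]
By Serre duality, $\Hom(E,\OO_x[i])=0$ unless $i\in\{1,2\}$. It follows that $E$ is locally isomorphic to a complex of two free modules in degrees $-2$ and $-1$. The differential is generically an isomorphism, so it is injective. Hence $E\cong\sG[1]$ for a nonzero sheaf $\sG$ whose support is locally the zero set of a determinant. This support is a projective surface, so $\chi(\sG\otimes H^n)$ is a polynomial of degree exactly two in $n$.

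On the other hand, $\chi(V_i\otimes E)=\alpha_i=\rank V_i$ for every $i$. By our assumption on $K_0(X)$, this gives $\chi(H^n\otimes E)=1$ for $n=0,1,2$. A polynomial of degree two cannot take the same value three times. This contradiction shows that $\varphi$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:mainderived}]
Choose a resolution $X\to U$ as in Theorem~\ref{thm:tower}, and an ample line bundle $H$ on $X$. By Theorem~\ref{thm:tilting}, there is a globally generated tilting bundle $F$ on $X$ with $\OO_X$ as a summand. The algebra $\End(F)$ has finite global dimension, so every class in $K_0(X)$ is a difference of classes of direct summands of bundles $F^{\oplus n}$. Add to $F$ the finitely many such summands needed to express $H$ and $H^2$. The result $\sV=\bigoplus_iV_i$ is again a globally generated tilting bundle, and Proposition~\ref{prop:moduli} applies to it. The statements about $A$ and its derived category follow from Section~\ref{sec:tilting}.
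\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
One implication is Theorem~\ref{thm:mainderived}. Conversely, let $F$ be a tilting bundle on a resolution $X$. In characteristic zero the trace makes $\OO_X$ a summand of $\sHom(F,F)$. Hence $H^i(X,\OO_X)=0$ for $i>0$, and the singularities are rational.
\end{proof}

\end{document}
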